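\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Set-Up}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf P}\newcommand{\CC}{\mathbf C}\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}\newcommand{\ZZ}{\mathbf Z}
\newcommand{\FF}{\mathbb F}\newcommand{\KK}{\mathbb K}\newcommand{\VV}{\mathbb V}
\newcommand{\Ag}{\mathcal A_g}\newcommand{\HH}{\mathfrak H}\newcommand{\fg}{\mathfrak g}
\newcommand{\OO}{\mathcal O}\newcommand{\EE}{\mathcal E}
\newcommand{\WW}{\mathcal W}\newcommand{\YY}{\mathcal Y}
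\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\irr}{irr}\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Irrationality of $\mathcal A_g$]{The Degree of Irrationality of the Moduli Space of Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The moduli space $\Ag$ of principally polarized abelian varieties is unirational for $g\le5$, and by work of Freitag, Tai and Mumford it is of general type for $g\ge7$ (\cite{Fr}, \cite{Tai}, \cite{Mu}). One would like to know how quickly it moves away from rationality as $g$ increases. We show here that its degree of irrationality grows faster than every power of $g$.

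Recall that for an irreducible variety $X$ of dimension $n$, $\irr(X)$ denotes the smallest degree of a dominant rational map $X\dra\PP^n$. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite{BDELU} bounded this invariant from below by the number of points that the canonical series separates, and computed it for very general hypersurfaces of large degree. Following a suggestion of Donagi, they asked for bounds on $\irr(\Ag)$ and $\irr(\mathcal M_g)$ \cite[Problem 4.4]{BDELU}.

There has been progress on several neighboring questions. Agostini, Barros and Lai gave upper bounds for moduli of K3 surfaces, abelian surfaces and hyperk\"ahler manifolds (\cite{ABL1}, \cite{ABL2}). Lower bounds are known when the dimension is fixed and a level structure grows (\cite{Ab}, \cite{HT}, \cite{Br}). Very recently Farkas \cite{Fa} proved a linear lower bound for the covering genus of $\mathcal M_g$. For $\Ag$ itself there is a natural barrier. The $n$-th root of the canonical volume, $n=\dim\Ag$, has order $g^4$, so estimates in terms of Seshadri constants can only be polynomial in $g$. Our main result passes this barrier.

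\begin{theoremalpha}\label{A}
There is a constant $c>0$ such that for all large $g$,
\[ \irr(\Ag)\ \ge\ g^{\,c\log g}. \]
\end{theoremalpha}

This is a consequence of a statement about curves. Write $\Ag=\Gamma\backslash\HH$ with $\Gamma=\Sp(2g,\ZZ)$, and let $\Ag^\circ$ be the open set over which $\Gamma/\pm1$ acts freely. Say that a variety mapping rationally to $\Ag^\circ$ has \emph{full monodromy} if its pull-back to $\Gamma'\backslash\HH$ is irreducible for every subgroup $\Gamma'\subseteq\Gamma$ of finite index.

\begin{theoremalpha}\label{B}
There is a constant $c>0$ such that for all large $g$, every curve $C\subseteq\Ag$ that passes through a very general point and has full monodromy satisfies $\gon(C)\ge g^{\,c\log g}$.
\end{theoremalpha}

\noindent Given a dominant map $\Ag\dra\PP^n$, the preimage of a very general line has full monodromy by Bertini's theorem. So Theorem \ref{B} implies Theorem \ref{A}. We have not been able to remove the monodromy hypothesis, so we do not obtain the same bound for the covering gonality. Nor do we prove anything about $\mathcal M_g$.

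The proof starts from the fact that subvarieties through a very general point are large. Let $M_k$ be the space of Siegel modular forms of even weight $k$, and let $h_Z(k)$ be the dimension of its restriction to a subvariety $Z$.

\begin{theoremalpha}\label{C}
There is a constant $C_0$ with the following property for all large $g$. If $Z\subseteq\Ag$ is an irreducible subvariety of dimension $q$ through a very general point, then for all even $k\ge g^{C_0}$,
\[ h_Z(k)\ \ge\ g^{-2}\,\big(g^{2/5}k\big)^q . \]
\end{theoremalpha}

Theorem \ref{C} is proved in \S1 by counting leading Fourier exponents. Suppose then that $C$ violates Theorem \ref{B}. In \S2 we enlarge $C$ to a variety $W$ of small dimension and degree, moving in a family that is almost unramified. In \S3 we show that any projective model of $W$ of small degree lies on a variety $Y$ with small canonical class, which satisfies all equations of low degree that hold on $W$. Because the canonical class of $\Ag$ is roughly $g$ times the Hodge class, the map $W\dra\Ag$ cannot extend to $Y$.

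The rest of the paper shows that for a suitable model it does extend. The cotangent bundle of $\Ag$ is the symmetric square of the Hodge bundle, so the parameters of an almost unramified family produce symmetric matrices with very few poles. These let us encode the Gauss--Manin connection, and the theta series of the lattice $E_8$, in equations of low degree (\S5). Both therefore extend to $Y$. A rigidity theorem for this theta series (\S4) then gives the forbidden map.

Several of the tools are borrowed. The count in \S1 combines Okounkov's use of leading terms \cite{Ok} with estimates on Fourier coefficients in the tradition of Siegel and Eichler (compare \cite{PY}, \cite{BG}). We cut down log canonical centers following Angehrn--Siu \cite{AS} and Helmke \cite{He}. The parameter count in \S3 is in the spirit of Napier--Ramachandran \cite{NR}. The recovery of matrices from traces in \S5 is a truncated form of the theory of pseudo-representations (\cite{Wi}, \cite{Ch}). Some open problems appear in \S6, and the Appendix collects what we need about log canonical centers.

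We work over $\CC$. Throughout, $n=g(g+1)/2$, the genus $g$ is sufficiently large, and implied constants are absolute. A point of $\Ag$ is very general if it lies on no proper subvariety defined over $\overline\QQ$. We write $\VV$ for the flat symplectic bundle of rank $2g$, $E\subseteq\VV$ for the Hodge bundle, and $\lambda=\det E$. A property holds \emph{along} a subvariety if it holds at its generic point.

\section{Subvarieties Through a Very General Point}

In this section we prove Theorem \ref{C}. The plan is to find a large convex body in which many lattice points are leading exponents of modular forms.

\begin{setup}
Let $J$ be the adjacency matrix of a tree on $g$ vertices that has valences $\le3$ and no non-trivial automorphism. (Attach a leaf to the third vertex of a path.) Put
\[ \eta=g^{-1/4},\qquad \kappa=g^{19/20}. \]
Fix a real symmetric matrix $Q$ whose entries $Q_{ij}$, $i\le j$, are linearly independent over $\QQ$ and lie within $g^{-10}$ of those of $I+\eta J$. For $\tau=X+iY\in\HH$ set
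\[ S=\kappa^{-1}Y^{-1},\qquad u(\tau)=\tr(QS), \]
and give $\ZZ^{2g}$ the norm
\[ \|(c,d)\|^2=\kappa^{-2}S^{-1}[c]+S[cX+d],\qquad\text{where } S[v]=vS\,{}^tv. \]
The matrix $S$ attached to $\gamma\tau$ is then the Gram matrix of the last $g$ rows of $\gamma\in\Gamma$. Finally, let $B=\{S\ge0:\tr(QS)\le g\}$.
\end{setup}

We compare the uniform probability measure on $B$ with the Wishart law of $\frac1{g+1}\sum_{i=1}^{g+1}{}^tz_iz_i$, where the $z_i$ are independent centered Gaussian vectors with covariance $Q^{-1}$. Its density on the positive cone is proportional to $\exp(-\frac{g+1}2\tr QS)$. Therefore
\begin{equation}\label{wish}
\text{uniform measure on }B\ \le\ \frac{n!\,e^n}{n^n}\cdot\text{Wishart}\ \le\ 3g\cdot\text{Wishart}.
\end{equation}

\begin{lemma}\label{good}
Choose $S$ uniformly in $B$, and $X$ uniformly modulo integral matrices. With probability $1-o(1)$:
\begin{enumerate}
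\item[(i)] the entries of $S$ are within $g^{-2/5}$ of those of $I-\eta J$;
\item[(ii)] $g^{-8}I\le S\le10I$;
\item[(iii)] $\|v\|^2\ge3/2$ for all $v\in\ZZ^{2g}$ other than $0$ and the vectors $\pm(0,e_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{wish} it suffices to show that each statement fails with probability $o(1/g)$ for the Wishart law. The mean of that law is $Q^{-1}=I-\eta J+O(\eta^2)$, so (i) follows from Bernstein's inequality. The upper bound in (ii) is the usual estimate for the norm of a Gaussian matrix. The lower bound holds because, by translation, $S\ge sI$ has probability $\exp(-\frac{g+1}2s\tr Q)$.

For real $v$, the variable $S[v]$ is distributed as $Q^{-1}[v]\,\chi^2_{g+1}/(g+1)$. So the probability $\pi(v)$ that $S[v]<3/2$ is at most $(5/|v|^2)^{(g+1)/2}$, and it is exponentially small in $g$ when $|v|^2\ge2$.

Consider first the vectors $(0,d)$. There are $e^{o(g)}$ of them with $|d|^2\le g/\log^2g$, and for any $\rho$ at most $O(1+\rho/g)^{g/2}$ with $|d|^2\le\rho$. Summing dyadically, their total contribution is exponentially small.

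If $c\ne0$ and $\|(c,d)\|^2<3/2$, then $|c|\le4\kappa$ by (ii). This leaves $O(\kappa/\sqrt g)^g$ choices of $c$. For each, $cX$ is uniform modulo $\ZZ^g$, so the expected number of admissible $d$ is at most $\int_{\RR^g}\pi=O(1/\sqrt g)^g$. The product $O(\kappa/g)^g$ is negligible.
\end{proof}

\begin{lemma}\label{reduced}
If $\tau$ satisfies \textup{(i)} and \textup{(iii)}, then $u(\gamma\tau)\ge u(\tau)+\eta^2$ for every $\gamma\in\Gamma$ such that $\pm\gamma$ is not a translation.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_g$ be the last rows of $\gamma$. Call $v_i$ short if $v_i=\pm(0,e_{\pi(i)})$, and long otherwise. The map $\pi$ is injective. Let $\Sigma$ be the sum of $\|v_i\|^2$ over the long rows. Up to an error $O(g^{-9}(g+\Sigma))$,
\[ u(\gamma\tau)=\sum_i\|v_i\|^2+2\eta\sum_{\text{edges }ij}\langle v_i,v_j\rangle , \]
and the first sum is at least $\tr S+\Sigma/4$.

Call an edge $ij$ faithful if $v_i,v_j$ are short with the same sign and $\pi(i)\pi(j)$ is an edge. Faithful edges contribute the same terms as their images do in $u(\tau)$. Suppose that $b$ edges are unfaithful. Then $b$ terms of $u(\tau)$, each equal to $-(2+o(1))\eta^2$, are left unmatched. An unfaithful edge with two short ends contributes at least $-o(\eta^2)$, and the edges with a long end contribute at least $-6\eta\Sigma$ in total.

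The inequality follows unless $b=\Sigma=0$. In that case $\pi$ is an automorphism of the tree and all signs agree, so $\pm\gamma$ is a translation.
\end{proof}

Write a modular form as $f=\sum a(T)e^{2\pi i\tr(T\tau)}$, with $T\ge0$ in the lattice of half-integral symmetric matrices. We give this lattice covolume $1$. The \emph{leading exponent} of $f$ is the unique $T$ with $a(T)\neq0$ that minimizes $\tr(QT)$, and we denote the minimum by $\nu(f)$. Put $B_k=\frac{k\kappa}{4\pi}B$.

\begin{proposition}\label{lead}
There is a constant $C_0$ such that for even $k\ge g^{C_0}$, at least $\frac12\vol(B_k)$ lattice points of $B_k$ are leading exponents of forms in $M_k$.
\end{proposition}

\begin{proof}
Let $V_0$ be the space of cusp forms of weight $k$ with $a(T)=0$ for all $T\in B_k$. We must show that its codimension among cusp forms is at least $\frac12\vol(B_k)$.

Use the invariant measure $\mu=dX\,d(Y^{-1}/4\pi)$. Let $\Omega$ be the set of $\tau$, modulo translations, that satisfy Lemma \ref{good} and
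\[ g-\eta^2/2\ \le\ u(\tau)\ \le\ g-g^{-2}. \]
The condition $u\le g-x$ has probability $(1-x/g)^n$, so $k^n\mu(\Omega)=(1-o(1))\vol(B_k)$. By Lemma \ref{reduced}, $\Omega$ injects into $\Ag$.

Let $\beta=\sum|f_i|^2\det Y^k$, the sum being over an orthonormal basis of cusp forms, and define $\beta_0$ in the same way for $V_0$. The reproducing kernel is a Poincar\'e series \cite[\S6]{Kl}:
\[ \beta(\tau)=(1+o(1))\,k^n\sum_{\gamma\in\Gamma/\pm1}z_\gamma^k,\qquad z_1=1,\quad |z_\gamma|\le\frac1{\cosh\log\|\gamma\|}, \]
where $\|\gamma\|$ is the operator norm for $\|\cdot\|$.

Suppose the eigenvalues of $Y$ lie between $g^{-10}$ and $g^{10}$. Counting entries, at most $(g^{O(1)}\rho)^{4g^2}$ elements have $\|\gamma\|\le\rho$. Hence $\beta\le g^{O(g^2)}k^n$. If moreover $\tau\in\Omega$, then $\|\gamma\|\ge1+g^{-9}$ for $\gamma\ne\pm1$. This follows from Lemma \ref{reduced}, and for translations from (ii). So $\beta=(1+o(1))k^n$ on $\Omega$ once $C_0$ is large.

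Now take $s=g^{-5}$. For $f\in V_0$, Parseval's identity gives
\[ \int|f(X+iY)|^2dX\le e^{-sk\kappa g}\int|f(X+i(Y-sQ))|^2dX, \]
while on $\Omega$
\[ \log\det Y-\log\det(Y-sQ)\le s\kappa(g-g^{-2})+O(s^2\kappa^2g)\le s\kappa g-g^{-7}. \]
Therefore $\int\beta_0\,dX\le e^{-k/g^7}g^{O(g^2)}k^n=o(k^n)$ for these $Y$. We conclude that $\codim V_0\ge\int_\Omega(\beta-\beta_0)\,d\mu=(1-o(1))\vol(B_k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume $q\ge1$. Spread $Z$ out to a family, and restrict to a general subfamily whose total space is generically finite over $\Ag$. The valuation $\nu$ of $\CC(\Ag)$ extends to the function field of the total space. The base has dimension $n-q$. By Abhyankar's inequality, the values of its function field span a $\QQ$-vector space of dimension at most $n-q$.

Hence there is a linear space $\Lambda$ of symmetric matrices, of codimension $q$, such that forms whose leading exponents are distinct modulo $\Lambda$ are linearly independent over the function field of the base. It remains to bound the number of lattice points of $B_k$ on a translate $\Lambda'$ of $\Lambda$.

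Use coordinates in which the lattice is $\ZZ^n$, and attach to each such point $T$ the unit cube centered at $T+gI$. These cubes lie in $(1+\frac1n)B_k$. By Markov's inequality, at least half of each cube lies within $\sqrt q$ of $\Lambda'+gI$.

The Wishart law, rescaled to this body, is log-concave and has standard deviation at least a constant times $k\kappa/\sqrt g=kg^{9/20}$ in every direction. Klartag and Lehec \cite{KL} proved that a log-concave probability density on $\RR^q$ is bounded by $O(1)^q(\det\mathrm{Cov})^{-1/2}$. Apply this to the marginal orthogonal to $\Lambda$, and note that the ball of radius $\sqrt q$ in $\RR^q$ has volume $O(1)^q$. By \eqref{wish}, the number of lattice points in question is at most
\[ 6e\,g\cdot O\big(1/kg^{9/20}\big)^q\cdot\vol(B_k). \]
The theorem now follows from Proposition \ref{lead}.
\end{proof}

\section{Covering Families with Small Ramification}

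From now on we assume that Theorem \ref{B} fails, and work towards a contradiction.

\begin{setup}\label{setup}
Let $C$ be a curve through a very general point, with full monodromy and with a function $t$ of degree $\delta$. We suppose that
\[ \ell\ :=\ 1+\frac{\log\delta}{\log g}\ \le\ c_0\log g . \]
Here $c_0$ is a small absolute constant, chosen so that the finitely many quantities of the form $e^{O(\ell)}$ that occur below are at most $g^{1/1000}$.

We may assume that $\lambda\cdot C\ge\delta$. Indeed, after a general change of coordinate on $\PP^1$, adjoin an $m$-th root of $t$ and use it in place of $t$. This multiplies $\lambda\cdot C$ by $m$ and preserves $\delta$. It also preserves full monodromy, because the covers of $C$ in question are unramified over $t=0$.

Let $\overline\Ag$ be the Satake compactification. Identify $C$ with its graph in $P=\overline\Ag\times\PP^1$, let $F$ be the class of a fiber of $P\to\PP^1$, and put
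\[ a=\lfloor\lambda\cdot C/\delta\rfloor,\qquad H=\lambda+aF. \]
Thus $H\cdot C\le3a\delta$.
\end{setup}

\begin{proposition}\label{W}
There is an effective $\QQ$-divisor $\Delta\sim_\QQ\varepsilon H$ on $P$, with $\varepsilon\le g^{-1/6}$, such that $(P,\Delta)$ is log canonical along $C$, and its minimal center $W$ containing $C$ satisfies
\[ q:=\dim W=O(\ell),\qquad H^q\cdot W\le a\,g^{O(\ell)}. \]
\end{proposition}

\begin{proof}
Put $r=g^3a\delta$. We first note:
\begin{quote}
$(*)$ If $\Delta\sim_\QQ\varepsilon H$ with $\varepsilon<1$ fails to be log canonical at $r$ points of $C$ lying over $\Ag^\circ$, then it fails to be log canonical along $C$.
\end{quote}
To see this, pass to level $8$, where $H$ is ample and globally generated and the canonical class is $K=(g+1)\lambda-2F$. If $(*)$ failed, the multiplier ideal $\mathcal J$ of a slightly smaller multiple of $\Delta$ would be trivial along $C$ and non-trivial over the $r$ points. But $\mathcal J(K+(n+2)H)$ is globally generated, by Nadel vanishing \cite[9.4.17]{PAG} and Castelnuovo--Mumford regularity. This gives $r\le(g+n+3)H\cdot C$, which is false.

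We start from $\Delta=0$ and cut down the center. Suppose the minimal center $Z\supseteq C$ has dimension $z$. For even $k$, put $m=\lceil zg^{1/5}k\rceil$. Choose $r$ points of $C$ over $\Ag^\circ$, and arcs in $Z$ through them that consist otherwise of general points of $Z$. Consider the sections in $M_k\otimes H^0(\OO_{\PP^1}(ka))$ whose restriction to $Z$ vanishes to order $m$ at the $r$ moving points. Let $V$ be the limit of these subspaces. Then
\begin{equation}\label{codim}
\codim V\le r\binom{m+z-1}{z}\le r\,(3g^{1/5}k)^z .
\end{equation}

Let $\mathfrak a$ be the base ideal of $V$. By Lemma \ref{cut}, semicontinuity and $(*)$, the pair $(P,\Delta+\frac{2z}m\mathfrak a)$ is not log canonical along $C$. Suppose that $V$ does not vanish on $Z$. Then by adding to $\Delta$ a divisor of class at most $2g^{-1/5}H$, we obtain a smaller center $Z'\subseteq Z$ on which $V$ vanishes.

First take $k$ to be the least even integer $\ge g^{C_0}$. Any subvariety $Z'\supseteq C$ dominates $\PP^1$. Applying Theorem \ref{C} to its fibers, we see that it imposes at least
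\[ ka\cdot g^{-2}(g^{2/5}k)^{z'-1}\ge a\,g^{-3}(g^{2/5}k)^{z'},\qquad z'=\dim Z', \]
conditions. So if $V$ vanishes on $Z'$, then
\[ (g^{2/5}k)^{z'}\le g^6\delta\,(3g^{1/5}k)^z . \]
As long as $z$ exceeds a large multiple of $\ell$, this forces $z'\le(1-c_1)z$ for an absolute constant $c_1>0$. In particular $V$ does not vanish on $Z$. After $O(\log g)$ steps we reach $z=O(\ell)$.

Now take $k$ large and divisible. By \eqref{codim} we can continue to cut unless $H^z\cdot Z\le z!\,r(3g^{1/5})^z$. This takes $O(\ell)$ further steps, so in all $\varepsilon=O(g^{-1/5}\log g)$.
\end{proof}

Since $W$ is normal along $C$, it has full monodromy. Spread $(W,\Delta)$ out to a family. It covers $P$, and we restrict to a general subfamily whose total space $\WW$ is generically finite over $P$. Let
\[ \FF\ \subseteq\ \KK=\CC(\WW) \]
be the function fields of the base and of the total space, and fix a transcendence basis $s_1,\dots,s_{n+1-q}$ of $\FF$. From now on $W$ denotes the generic member of the family. The variety $\WW$ has full monodromy, and keeps it after any finite extension of $\FF$.

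Let $\widetilde W$ be a smooth projective model of the level $8$ cover of $W$, mapping to $\widetilde{\mathcal A}\times\PP^1$, where $\widetilde{\mathcal A}$ is a smooth toroidal compactification of level $8$. The bundles $E\subseteq\VV$ extend to $\widetilde{\mathcal A}$, the connection has logarithmic poles, and $\Sym^2E=\Omega^1_{\widetilde{\mathcal A}}(\log)$ \cite{FC}. Let $R$ be the restriction to $\widetilde W$ of the ramification divisor of the total space over $\widetilde{\mathcal A}\times\PP^1$.

\begin{definition}
The \emph{height} of a divisor $B$ on $\widetilde W$ is $\hgt(B)=B\cdot H^{q-1}/H^q$. A set of rational functions, or of rational sections of $\End\VV$, has height $\le h$ if all of their poles are bounded by a single effective divisor of height $\le h$.
\end{definition}

\begin{corollary}\label{ram}
One has $\frac12\le\hgt(\lambda)\le1$, $\hgt(aF)\le1$ and $\hgt(R)\le g^{-1/6}$.
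\end{corollary}

\begin{proof}
If $q=1$ then $W=C$, and the first inequality comes from the choice of $a$. If $q\ge2$ it comes from $F^2=0$, which gives $\lambda\cdot H^{q-1}\ge\frac{q-1}qH^q$. Finally $R\sim K_{\widetilde W}-K_{\widetilde{\mathcal A}\times\PP^1}$, so the last inequality follows from subadjunction \eqref{subadj}.
\end{proof}

\section{Hulls with Small Canonical Class}

A plane curve of large degree lies on a surface with much smaller canonical class, and every equation of low degree satisfied by the curve holds on that surface. We need a version of this for $W$.

Let $S\subseteq\KK$ be a finite set such that
\begin{equation}\label{S}
\hgt(S)\le g^{9/10},\qquad\log|S|\le g^{1/100},\qquad\FF(S)=\KK .
\end{equation}
Identify $W$ with its birational image under $(S,t)$ in $\Pi=\PP^N\times\PP^1$, where $N=|S|$, and put $L=\OO_\Pi(1,a)$. The pull-back of $L$ has height at most $g^{9/10}+1$. So by Proposition \ref{W} and the Hodge-type inequalities \cite[\S1.6]{PAG},
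\[ L^q\cdot W\le aD,\qquad\text{where } D=g^{O(\ell)}. \]

\begin{proposition}\label{hull}
There is an integer $q_1=O(\ell)$, independent of $S$, with the following property. After a finite extension of $\FF$, there exist an integer $e$ with $10q_1\le e\le g^{3/100}$ and a subvariety $Y$ of dimension $\le q_1$ with $W\subseteq Y\subseteq\Pi$. It is normal along $W$, and on its normalization $Y^\nu$:
\begin{enumerate}
\item[(a)] $eL-K_{Y^\nu}$ is $\QQ$-effective;
\item[(b)] no effective $\QQ$-divisor of class $50eL$ has coefficient $\ge1$ along a prime divisor containing $W$;
\item[(c)] if $Y$ is smooth along $W$, then no effective $\QQ$-divisor of class $50eL$ has multiplicity $>q_1$ along $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
We obtain $Y$ as the minimal center $Z\supseteq W$ of a pair $(\Pi,\Delta)$ that is log canonical along $W$. Start from $\Delta=0$, and write $z=\dim Z$.

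\emph{Step 1.} Put $e_0=4q+4\log(2(N+1)D)+4=O(g^{1/100})$, and suppose that $z>4e_0$. We claim that there is an effective $\QQ$-divisor $G$ of bidegree $(1,a/z)$ that does not contain $Z$ and has multiplicity $\ge1-e_0/z$ along $W$.

A general linear projection maps $Z$ dominantly to $\PP^{z-1}\times\PP^1$, so it suffices to construct $G$ there. Take $k$ large and divisible, $b=ka/z$, and $m=\lceil k(1-e_0/z)\rceil$. A form of bidegree $(k,b)$ has multiplicity $\ge m$ along $W$ if its derivatives of order $<m$ in $z-q$ general directions of $\CC^z$ vanish on $W$. By Riemann--Roch, for $l\le k$ vanishing on $W$ imposes at most
\[ 2zD\,b\binom{l+q-1}{q-1}+O(k^{q-1}) \]
conditions on forms of bidegree $(l,b)$. The ratio of conditions to parameters is therefore asymptotically at most
\[ 2zD\sum_{j<m}\binom{j+z-q-1}{z-q-1}\binom{k-j+q-1}{q-1}\Big/\binom{k+z-1}{z-1}. \]
The factor after $2zD$ tends to the probability that $q$ given barycentric coordinates of a random point of the $(z-1)$-simplex add up to more than $e_0/z$. This equals the probability that a binomial variable with parameters $(z-1,e_0/z)$ is less than $q$, which is at most $2^q(1-e_0/2z)^{z-1}\le2^q\exp(-e_0/4)$. The ratio is thus less than $1$, and the claim follows.

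Replace $\Delta$ by $\Delta+cG$, where $c$ is the log canonical threshold along $W$, and repeat until $z\le4e_0$. To control the class of $\Delta$, let $d$ be the threshold of the ideal of $W$ with respect to $(\Pi,\Delta)$. Initially $d\le N$. At every stage $d\le z$, by Lemma \ref{cut} and semicontinuity. Each step lowers $d$ by at least $c(1-e_0/z)\ge c/2$. Summing over the steps,
\[ \sum\frac cz\le2(1+\log N),\qquad\sum c\le N+2e_0(1+\log N). \]
So at the end $K_\Pi+\Delta\le O(g^{2/100})L$.

\emph{Step 2.} Let $j=\lfloor g^{1/100}\rfloor$. If a section of $jL$ vanishes on $W$ but not on $Z$, use it to cut down $Z$. This adds at most $jL$ to $\Delta$, and happens at most $4e_0$ times. When no such section remains, $Z$ and $W$ impose the same number of conditions on $jL$. Hence
\[ (ja+1)\binom{j+z-1}{z-1}\le j^qaD+q, \]
which gives $z\le q_1$ for some $q_1=O(\ell)$. After adding a general ample divisor to $\Delta$, we have $K_\Pi+\Delta+L\sim_\QQ eL$ for an integer $e$ with $10q_1\le e=O(g^{2/100})$.

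\emph{Step 3.} Property (a) holds for $Z$ by \eqref{subadj}. Suppose that a divisor $B$ on $Z^\nu$ violates (b) or (c). Take the section defining a large multiple of $B$, and multiply it by a fixed element of the conductor of $Z$ that does not vanish on $W$. The product extends to $\Pi$. This gives a $\QQ$-divisor $G$ of class at most $51eL$ that restricts to $B$ near the generic point of $W$.

By Lemma \ref{cut}, the threshold of $G$ along $W$ is at most $1$. So we can cut down $Z$ again, at the price of replacing $e$ by $52e$. This can happen at most $q_1$ times, and $52^{q_1}\le g^{1/1000}$.
\end{proof}

Write $\YY\supseteq\WW$ for the total space of $Y$. Let $L_\infty\in|L|$ be the hyperplane at infinity plus $a$ times the fiber $t=\infty$. Let $\mathcal R_j$ be the space of functions on $Y^\nu$ with poles bounded by $jL_\infty$.

\begin{corollary}\label{hullcor}
Let $y_1,\dots,y_d$, where $d=\dim Y$, be affine coordinates of $\Pi$ that are algebraically independent on $Y$.
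\begin{enumerate}
\item[(i)] A function in $\mathcal R_{50e}$ that vanishes on $W$ is zero.
\item[(ii)] $\YY$ is smooth along $\WW$, with \'etale coordinates $(s,y)$. There is a function $\sigma\in\mathcal R_{5e}$, not vanishing on $W$, such that $\sigma\,\partial(\mathcal R_j)\subseteq\mathcal R_{j+6e}$ for each partial derivative $\partial$ in these coordinates.
\item[(iii)] No rational map $\YY\dra\Ag$ that is regular along $\WW$ extends the given map $\WW\dra\Ag$.
\end{enumerate}
\end{corollary}

\begin{proof}
Statement (i) follows from (b).

For (ii), the divisor $B=\operatorname{div}(ds\wedge dy)+2dL_\infty$ on $Y^\nu$ is effective, of class $K_{Y^\nu}+2dL$. By (a) and (b) it does not contain $W$. Applied to a general projection, which is quasi-finite along $W$, this shows by purity of the branch locus that $Y$ is smooth along $W$. Applied to the given $y_i$, it shows that $(s,y)$ are \'etale coordinates.

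By (a) and Lemma \ref{nonvan}, the class $5eL-B$ has a non-zero section $\sigma$. By (i), $\sigma$ does not vanish on $W$. For $f\in\mathcal R_j$, write $\partial f$ as a ratio of top forms. This shows that its poles are bounded by $B+(j+1)L_\infty$, and (ii) follows.

Suppose that $\varphi$ is a map as in (iii). The product of the even theta constants is a cusp form of slope less than $9$. So by Tai's extension theorem \cite{Tai}, for divisible $k$ there is a form $F_0\neq0$ such that $F_0f\,(d\tau)^{\otimes k}$ is regular on a smooth projective model of $\Ag$ for all $f\in M_{kg/2}$.

Pull these forms back by $\varphi$, and complete them to pluricanonical forms on $\YY$ by wedging with some of the $ds_i$ and $dy_i$. Then multiply by a section of $k(eL-K_{Y^\nu})$. We obtain non-zero functions
\[ u_f\in\mathcal R_{2ek}\qquad\text{with}\qquad u_f/u_{f'}=\varphi^*(f/f'). \]
They all have the same multiplicity $j$ along $W$, and $j\le kq_1$ by (c).

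Apply to them a suitable product of $j$ operators $\sigma\,\partial/\partial y_i$. The resulting functions lie in $\mathcal R_{8ekq_1}$, and their restrictions to $W$ are non-zero and still have ratios $f/f'$. Since $M_{kg/2}$ has no base points, comparing heights gives
\[ \frac{kg}4\ \le\ 8ekq_1\,(g^{9/10}+1). \]
This is absurd, as $e\le g^{3/100}$.
\end{proof}

\section{Rigidity of the Theta Series of $E_8$}

This section does not depend on the previous ones. Its goal is a criterion for extending maps to $\Ag$.

Let $\theta\in M_4$ be the theta series of the lattice $E_8$. It spans $M_4$, by Freitag's theorem on singular forms \cite{Fr}. Put $G=\Sp(2g,\CC)$, with Lie algebra $\fg$. View $\HH$ as an open subset of the Lagrangian Grassmannian, over which $\VV$ is trivial and $E$ is tautological. Write $*$ for the symplectic adjoint.

A Lagrangian complement to $E$ is the same as an idempotent $p\in\End\VV$ with image $E$ and $p+p^*=1$. It gives a connection $p\circ\nabla$ on $E$, and so one on $\lambda$. This is a bijection between complements and connections on $\lambda$, since both are torsors under $\Sym^2E=\Omega^1$. Thus each nowhere vanishing local section $\phi$ of $\lambda^4$ is horizontal for a unique idempotent $p_\phi$. An idempotent arises locally in this way if and only if
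\begin{equation}\label{closed}
\tr(p\,\nabla p\wedge\nabla p)=0 .
\end{equation}

An element $\xi\in\fg$ induces a vector field $D_\xi$, characterized by
\begin{equation}\label{KS}
(\nabla_{D_\xi}p)\,p=(1-p)\,\xi\,p,
\end{equation}
and a Lie derivative $\mathcal L_\xi$ on $\lambda^4$. Define multilinear forms on $\fg$ by
\[ \Theta_j(\xi_1,\dots,\xi_j)=\phi^{-1}\mathcal L_{\xi_1}\cdots\mathcal L_{\xi_j}\phi . \]
They can be computed from $p=p_\phi$ by the recursion $\Theta_0=1$,
\begin{equation}\label{rec}
\Theta_{j+1}(\xi,\,\cdot\,)=\nabla_{D_\xi}\Theta_j-4\tr(p\xi)\,\Theta_j .
\end{equation}

For vectors $v,v'$ put $vv'=v\langle v',\cdot\rangle+v'\langle v,\cdot\rangle\in\fg$. Call $\phi$ \emph{singular} if
\begin{equation}\label{sing}
\det\big(\mathcal L_{v_iv'_j}\big)_{1\le i,j\le9}\,\phi=0
\end{equation}
whenever all the $v_i,v_j'$ lie in one Lagrangian subspace. This condition is linear and $G$-invariant.

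The section $\theta$ is singular. Indeed, for the Lagrangian at infinity the operators are translations, and \eqref{sing} says that the Fourier exponents of $\theta$ have rank $\le8$. The other cases follow because $\Gamma$ is Zariski dense in $G$. Density also shows that $\{\xi:\mathcal L_\xi\theta\in\CC\theta\}$ is an ideal of $\fg$. It does not contain the translations, so it is zero. Thus
\[ \mathfrak s:=\CC\theta+\mathcal L_\fg\theta\ \cong\ \CC\oplus\fg . \]

For $\phi=\theta$, the forms $(\Theta_1,\dots,\Theta_m)$ attach to each point of $\Ag^\circ$ a $G$-orbit in $\bigoplus_{j\le m}(\fg^*)^{\otimes j}$. Let $\mathcal Z_m$ be the closure of the union of these orbits.

\begin{lemma}\label{birat}
For $m\gg0$, pull-back identifies $\CC(\mathcal Z_m)^G$ with $\CC(\Ag)$.
\end{lemma}

\begin{proof}
By Rosenlicht's theorem we must show that general points have distinct orbits. Consider the closure of the set of pairs of points with the same orbit. For $m\gg0$ it is independent of $m$. Let $\Sigma$ be a component that dominates $\Ag$.

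At a very general point $(\tau_1,\tau_2)$ of $\Sigma$, some $\gamma\in G$ takes $\tau_1$ to $\tau_2$ and takes the germ of $\theta$ to a multiple of the germ of $\theta$. The infinitesimal stabilizer of $\CC\theta$ is zero, so only countably many $\gamma$ occur. Hence $\Sigma$ is locally the graph of a single $\gamma$.

Since $\Sigma$ is algebraic, analytic continuation shows that $\gamma$ commensurates $\Gamma$. So $\gamma$ is a multiple of a rational similitude, and it is real because it takes $\tau_1$ into $\HH$. Now the stabilizer of $\CC\theta$ in $\Sp(2g,\RR)$ is discrete and contains $\Gamma$. It equals $\Gamma$, because $\Gamma$ has minimal covolume \cite{DHK}. Thus $\Sigma$ is the diagonal.
\end{proof}

\begin{lemma}\label{cont}
Let $\Sigma\subseteq\HH$ be the preimage of a proper algebraic subset of $\Ag$. A singular germ that continues analytically along every path in $\HH\smallsetminus\Sigma$ extends to a single-valued holomorphic section on $\HH$.
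\end{lemma}

\begin{proof}
We claim that along every hypersurface component of $\Sigma$, the general conormal vector is a symmetric matrix of rank $\ge9$. Otherwise the Gauss map of that component has rank less than $8g$, so the component is swept out by pieces of affine lines \cite[\S2]{GH}. By the Ax--Lindemann theorem \cite{PT}, maximal algebraic subsets of $\Sigma$ are weakly special. So a divisor of $\Ag$ is covered by weakly special subvarieties of positive dimension.

Since $G$ is simple, each of these lies in one of the countably many proper special subvarieties. The divisor is therefore special. But $\HH$ has no totally geodesic complex hypersurface when $g\ge3$, and the claim follows.

Let $z_1=0$ be a local equation of $\Sigma$ at a general point of such a component. By the claim, the real hypersurface $\operatorname{Re}z_1=0$ is non-characteristic there for one of the constant coefficient operators \eqref{sing}. Zerner's theorem \cite[9.4.7]{Ho} says that a holomorphic solution on one side of a non-characteristic real hypersurface extends across it. So every branch of our germ on $\operatorname{Re}z_1>0$ extends to a full neighborhood of the point.

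Small loops around $\Sigma$ therefore act trivially on all branches. As $\HH$ is simply connected, the germ is single-valued. It extends over the rest of $\Sigma$ by Hartogs' theorem.
\end{proof}

\begin{definition}
Let $\WW$ be a smooth variety with a submersion to $\Ag^\circ$. A \emph{singular thickening} of $\WW$ consists of:
\begin{enumerate}
\item[(i)] a smooth variety $\YY\supseteq\WW$, with an algebraic foliation of which $\WW$ is a leaf;
\item[(ii)] an algebraic bundle of algebras with involution on $\YY$, with a flat connection along the leaves and a section $p'$, restricting on $\WW$ to $(\End\VV,*,\nabla,p_\theta)$.
\end{enumerate}
We require that on each local leaf near $\WW$, in a flat frame, $p'$ be the pull-back of $p_\phi$ under a submersion to $\HH$, for some singular $\phi$.
\end{definition}

\begin{theorem}\label{rigid}
Suppose that $\WW$ has full monodromy, and has codimension $r\le\sqrt g$ in a singular thickening $\YY$. Then $\WW\to\Ag$ extends to a rational map $\YY\dra\Ag$ that is regular along $\WW$.
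\end{theorem}

\begin{proof}
Near a general point of $\WW$, the leaves give a holomorphic family $\phi_z$ of singular germs, with $z\in(\CC^r,0)$ and $\phi_0=\theta$. It is well defined up to the action of germs of maps $(\CC^r,0)\to(G\times\CC^*,1)$. We claim that for every $j$ one can arrange that $\phi_z=\theta+O(z^j)$.

Suppose instead that there is a largest such $j$. The infinitesimal stabilizer of $\theta$ is zero, so any two normalizations achieving this $j$ agree modulo $O(z^j)$. The term of degree $j$ therefore defines a canonical non-zero linear map
\[ \Sym^j(N_{\WW/\YY})\longrightarrow\{\text{singular germs}\}/\mathfrak s . \]
Being canonical, it continues along every path in $\WW$, compatibly with the linear holonomy on $N_{\WW/\YY}$.

Restrict to a subvariety of $\WW$ that is finite and \'etale over an open subset of $\Ag$. Lemma \ref{cont} shows that the image $M$ of this map consists of classes of holomorphic sections on $\HH$. By full monodromy, $\pi_1(\WW)$ surjects onto $\Gamma/\pm1$. So $M$ is a representation of $\Gamma$, and the Zariski closure of the image of $\Gamma$ is a quotient of an algebraic subgroup of $\mathrm{GL}_r$.

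Since $r^2<\dim G$, this image is finite by superrigidity \cite{Ma}. It is then a quotient of a finite subgroup of $\mathrm{GL}_r$. By Jordan's theorem \cite{Co}, it has an abelian normal subgroup of index less than $2^g$. On the other hand, by the congruence subgroup property \cite{BMS}, every non-trivial finite quotient of $\Gamma$ maps onto one of the simple groups $\mathrm{PSp}(2g,\ZZ/p)$, which have order greater than $2^g$. So $\Gamma$ acts trivially on $M$.

Now $H^1(\Gamma,\CC\oplus\fg)=0$ \cite{Ma}, so every class in $M$ is represented by a modular form of weight $4$. But $M_4=\CC\theta\subseteq\mathfrak s$. Hence $M=0$, and this contradiction proves the claim.

The recursion \eqref{rec} defines algebraic tensors $\Theta_1,\dots,\Theta_m$ on $\YY$. By the claim, they satisfy the equations of $\mathcal Z_m$ to infinite order along $\WW$, and hence identically. The theorem now follows from Lemma \ref{birat}.
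\end{proof}

\section{Proof of the Main Theorem}

We return to Set-Up \ref{setup}. We will choose $S$ so that the hull of \S3 maps to a singular thickening of $\WW$. Theorem \ref{rigid} will then contradict Corollary \ref{hullcor}(iii).

Let $\EE$ be the $\KK$-algebra of rational sections of $\End\VV$ on $\WW$. We now write $\fg\subseteq\EE$ for its skew elements, and put $p=p_\theta$. The poles of $p$ are bounded by the divisor of $\theta$, which has height $\le4$. (At the boundary, use logarithmic connections on $\lambda$.)

For $\xi\in\fg$, extend $D_\xi$ to a derivation of $\KK$ by $D_\xi t=0$. Together with $\partial_t$, these span all derivations of $\KK$. A rational $1$-form $\alpha$ on $\WW$ determines an element
\[ \alpha^\sharp\in p\,\fg\,(1-p)=\Sym^2E,\qquad\text{by}\quad\alpha(D_\xi)=\tr(\xi\alpha^\sharp). \]

By an \emph{elementary operation} on elements of $\KK$ and $\EE$ we mean one of
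\[ u\pm v,\quad uv,\quad\tr u,\quad u^*,\quad\nabla_{D_\xi}u,\quad\nabla_{\partial_t}u,\quad(df)^\sharp,\quad\tr(v\nabla u)^\sharp . \]
If the inputs have poles bounded by a divisor $B\ge R$, then the output has poles bounded by $4B$.

The next lemma is where the small ramification is used.

\begin{lemma}\label{xm}
There are elements $x,m\in\EE$ such that:
\begin{enumerate}
\item[(i)] $x$ has $2g$ distinct eigenvalues, and in an eigenbasis for $x$ no entry of $m$ is zero;
\item[(ii)] $m$, together with the coefficients of the polynomials
\[ \chi(c)=\det(c-x),\qquad N(c)=\adj(c-x)=\textstyle\sum N_jc^j, \]
forms a set of height $O(g^{5/6})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $(ds_i)^\sharp$ are regular sections of $\Sym^2E\,(R)$. They span a subspace $\mathcal N\subseteq\Sym^2E$ of codimension $\le q$. We first check that the determinant is non-zero and reduced on $\mathcal N$.

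Let $U\subseteq E^*$ have dimension $1$ or $2$. Requiring $U$ to lie in the kernel imposes $g$ or $2g-1$ conditions on $\mathcal N$, unless $U\cdot E^*$ meets $\mathcal N^\perp$ non-trivially. In that case at most $q$ conditions are lost. A non-zero element of $U\cdot E^*$ has rank $\le4$, and its image meets $U$. So the exceptional $U$ have codimension at least $g-4-q\ge q+2$ in their Grassmannian.

It follows that the degenerate elements of $\mathcal N$ form a proper subset. Outside codimension $2$ in $\mathcal N$, their kernel is spanned by a single vector $v$ with $v^2\notin\mathcal N^\perp$. At such a point the determinant has non-zero differential, as required.

Let $\zeta_0,\dots,\zeta_3:E^*\to E$ be general $\CC$-linear combinations of the $(ds_i)^\sharp$, and put
\[ x_0=\zeta_1\zeta_0^{-1},\qquad m_0=\zeta_2\zeta_0^{-1}\zeta_3\zeta_0^{-1}. \]
Then $x_0$ has distinct eigenvalues. In an eigenbasis that is orthonormal for $\zeta_0$, each row of an element of $\mathcal N$ ranges over a subspace of codimension $\le q<g/2$. Two such subspaces are not orthogonal, so no entry of $m_0$ vanishes. Moreover
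\[ \det(c-x_0)=\frac{\det(c\zeta_0-\zeta_1)}{\det\zeta_0},\qquad\adj(c-x_0)=\frac{\zeta_0\adj(c\zeta_0-\zeta_1)}{\det\zeta_0}. \]
The poles of these expressions are bounded by the zero divisor of $\det\zeta_0$, viewed as a section of $2\lambda+gR$. By Corollary \ref{ram} it has height $O(g^{5/6})$.

Finally, use $p$ and $\zeta_0$ to identify $\VV$ with $E\oplus E$. Take $x=x_0\oplus(x_0+c_1)$ for a general constant $c_1$, and let all four blocks of $m$ be $m_0$.
\end{proof}

The products $N_imN_j$ form a basis of $\EE$, which we fix. From it we get spanning sets of $\fg$ and of $p\fg(1-p)$ by a few elementary operations.

At a root of $\chi$ the matrix $N(c)$ has rank one. This gives two families of congruences. First, for $u,v\in\EE$,
\begin{equation}\label{c1}
\tr\big(N(c)uN(c)v\big)-\tr\big(N(c)u\big)\tr\big(N(c)v\big)\equiv0\pmod{\chi(c)} .
\end{equation}
Second, let $\zeta$ be a $\CC$-linear combination of our spanning set of $p\fg(1-p)$. Let $u_i,u_j'$ be of the form $(1+\zeta)(1-p)b$, with $b$ in the basis, and put
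\[ \xi_{ij}=u_iN(c)u_j'^*-\big(u_iN(c)u_j'^*\big)^*. \]
At a root of $\chi$ we have $\xi_{ij}=v_iv_j'$, with all the vectors in the Lagrangian $(1+\zeta)\ker p$. As $\theta$ is singular,
\begin{equation}\label{c2}
\sum_{\pi\in\mathfrak S_9}\operatorname{sgn}(\pi)\,\Theta_9(\xi_{1\pi(1)},\dots,\xi_{9\pi(9)})\equiv0\pmod{\chi(c)} .
\end{equation}
We read \eqref{c2} coefficient by coefficient in $\zeta$. Since $\chi$ is monic, Gauss's lemma shows that in both congruences the quotient by $\chi$ obeys the same bound on poles as the left side.

\begin{proof}[Proof of Theorem \ref{B}]
\emph{Step 1: The set $S$.} We define finite sets $S_0\subseteq S_1\subseteq\cdots\subseteq\KK$. Let $S_0$ consist of $t$, the $s_i$, and the coefficients of $\chi$. Given $S_i$, call an element \emph{small} if it is obtained from $S_i$, $p$, $m$ and the $N_j$ by a bounded number of elementary operations.

The argument below involves only small elements built with an absolutely bounded number of operations, together with the coefficients of the corresponding quotients in \eqref{c1} and \eqref{c2}. Let $S_{i+1}$ consist of $S_i$ and all functions of these two kinds. Then
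\[ \hgt(S_i)\le e^{O(i+1)}g^{5/6},\qquad\log|S_i|\le e^{O(i+1)}\log g . \]

We claim that $\FF(S_i)=\KK$ for $i\ge q+2$. For some $1\le i\le q+1$, the field $\KK_1=\FF(S_{i+1})$ is algebraic over $\FF(S_i)$. It is then stable under the derivations $D_\xi$, for $\xi$ in our spanning set. The trace form shows that the $\KK_1$-span of our basis is a subalgebra of $\EE$, that it contains $p$, and that it is stable under $*$ and the $\nabla_{D_\xi}$.

By \eqref{rec}, all the $\Theta_j$ are therefore defined over $\KK_1$. So $\KK_1\supseteq\CC(\Ag)$ by Lemma \ref{birat}. It also contains $\FF$ and $t$, and these fields together generate $\KK$. This proves the claim.

Thus $S=S_{q+q_1+3}$ satisfies \eqref{S}. Let $Y$ be the hull given by Proposition \ref{hull}. Each $f\in S$ is the restriction of a coordinate function $f'$ on $Y$. By Corollary \ref{hullcor}(i):
\begin{equation}\label{lift}
\text{relations of bounded degree among the $f\in S$ hold among the $f'$.}
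\end{equation}

\emph{Step 2: Lifting derivations.} Since $\dim Y\le q_1$, there is an index $i$, with $q+2\le i\le q+q_1+2$, such that $\FF(S_{i+1}')$ is algebraic over $\FF(S_i')$. From now on ``small'' refers to this $i$. Choose coordinates $y_1,\dots,y_d$ as in Corollary \ref{hullcor}, in such a way that $y_1,\dots,y_b\in S_i'$ form a transcendence basis of $\FF(S_i')$.

Let $\OO$ be the ring of functions on $\YY$ that are regular along $\WW$ and algebraic over $\FF(y_1,\dots,y_b)$. The map $(s,y_1,\dots,y_b)$ is smooth along $\WW$. So $\OO$ is a local ring of a smooth variety $\YY_1$, on which these functions are \'etale coordinates. It contains $S_{i+1}'$, and its residue field is $\KK$. We thus have
\[ \WW\subseteq\YY_1\quad\text{of codimension}\le q_1, \]
and a rational map $\YY\dra\YY_1$ that is regular along $\WW$ and the identity on it.

Let $D$ be $\partial_t$, or $D_\xi$ with $\xi$ small. Define a derivation $D'$ of $\OO$ by requiring $D'f'=(Df)'$ when $f'$ is one of the \'etale coordinates. By the chain rule, $D'$ is tangent to $\WW$ and induces $D$ there. For any small function $f$, the function $\sigma\cdot(D'f'-(Df)')$ lies in $\mathcal R_{6e+2}$ and vanishes on $W$. Hence
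\begin{equation}\label{der}
D'f'=(Df)'\qquad\text{for all small }f .
\end{equation}

\emph{Step 3: Lifting matrices.} The polynomial $\chi'$, obtained by lifting the coefficients of $\chi$, has simple roots $c_1,\dots,c_{2g}$ in a local \'etale extension $\widetilde\OO$ of $\OO$. For a word $w$ of bounded length in small elements of $\EE$, put $[w]=(\tr w)'$. Extend this $\widetilde\OO$-linearly to formal combinations of words, and set
\[ e_\alpha=N(c_\alpha)\Big/\prod_{\beta\ne\alpha}(c_\alpha-c_\beta). \]
By Lagrange interpolation, $\sum e_\alpha$ is the leading coefficient of $N$, which is $1$. By \eqref{c1} and \eqref{lift},
\begin{equation}\label{rk1}
[e_\alpha u\,e_\alpha v]=[e_\alpha u]\,[e_\alpha v].
\end{equation}

The elements $\kappa_\alpha=[e_1me_\alpha m]$ are units, by Lemma \ref{xm}(i). For small $u\in\EE$, define a matrix $u'$ over $\widetilde\OO$ by
\[ u'_{\alpha\beta}=\kappa_\beta^{-1}\,[e_1me_\alpha\,u\,e_\beta m]. \]
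Applying \eqref{rk1} first to $e_\gamma$ and then to $e_1$, we find
\begin{align*}
\kappa_\gamma\,[e_1me_\alpha ue_\gamma ve_\beta m]&=[e_\gamma me_1m\,e_\gamma ve_\beta me_1me_\alpha u]\\
&=[e_1me_\alpha ue_\gamma m]\,[e_1me_\gamma ve_\beta m].
\end{align*}
Dividing by $\kappa_\gamma\kappa_\beta$ and summing over $\gamma$ gives $(uv)'=u'v'$. In the same way $u'_{\alpha\alpha}=[e_\alpha u]$, so $\tr u'=(\tr u)'$.

Along $\WW$, the matrix $u'$ is just $u$ written in an eigenbasis for $x$. So our basis of $\EE$ lifts to a basis of the matrix algebra, with Gram matrix invertible over $\OO$. Its $\OO$-span $\EE'$ is therefore an algebra containing $u'$ for every small $u$. By \eqref{rk1}, the lift $N'(c_1)$ has rank one.

Define an $\OO$-linear map $*$ on $\EE'$, and connections $\nabla_{D'}$ along the derivations $D'$, by requiring
\begin{equation}\label{ops}
(u')^*=(u^*)',\qquad\nabla_{D'}u'=(\nabla_Du)'
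\end{equation}
for $u$ in the basis. The identities
\[ \tr(u^*v)=\tr(uv^*),\qquad D\tr(uv)=\tr(v\nabla_Du)+\tr(u\nabla_Dv) \]
lift, by \eqref{lift} and \eqref{der}. Pairing with the basis, we see that \eqref{ops} holds for all small $u$. In particular $*$ is an involution, and each $\nabla_{D'}$ is a derivation of $\EE'$ that commutes with it. The element $p'$ is an idempotent with $p'+p'^*=1$.

\emph{Step 4: The thickening.} The formulas
\[ D_\xi f=\tr\big(\xi\,(df)^\sharp\big),\qquad\tr(v\nabla_{D_\xi}u)=\tr\big(\xi\tr(v\nabla u)^\sharp\big) \]
lift as well. They show that $D_\xi'$ and $\nabla_{D'_\xi}$ depend $\OO$-linearly on $(1-p')\xi'p'$. So the $D_\xi'$ and $\partial_t'$ span a distribution of rank $n+1$ on $\YY_1$, tangent to $\WW$, and $\EE'$ has a connection along it.

Let $D_1,D_2$ be two of our derivations. Their commutator kills $t$, so it equals $D_\xi$ for the small element $\xi=(\nabla_{[D_1,D_2]}p)p$. Checking on coordinates and on the basis, we deduce from \eqref{der} and \eqref{ops} that the distribution is integrable and the connection is flat.

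Now fix a local leaf near $\WW$, and a flat frame on it. The identities \eqref{KS} and $\nabla_{\partial_t}p=0$ lift. Hence the image of $p'$ defines a submersion from the leaf to $\HH$, and $p'$ is pulled back along it. The identity \eqref{closed} lifts, so $p'$ comes from some $p_\phi$.

By \eqref{rec}, the form $\Theta_9$ of $\phi$, evaluated on lifts of small elements, is the lift of the form $\Theta_9$ of $\theta$. Lift \eqref{c2} and put $c=c_1$. Since $N'(c_1)$ has rank one, we obtain \eqref{sing} for $\phi$, for all vectors in $(1+\zeta')\ker p'$. These Lagrangians are Zariski dense, so $\phi$ is singular.

Thus, after shrinking, $\YY_1$ is a singular thickening of $\WW$. By Theorem \ref{rigid}, the map $\WW\dra\Ag$ extends to $\YY_1$, and hence to $\YY$. This contradicts Corollary \ref{hullcor}(iii). Therefore $\ell>c_0\log g$, which is Theorem \ref{B}.
\end{proof}

\section{Open Problems}

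We close with three questions that the argument leaves open.

\begin{problem}
Is the covering gonality of $\Ag$ superpolynomial in $g$?
\end{problem}

\noindent Full monodromy was used only in Theorem \ref{rigid}. Without it, $\theta$ can deform among modular forms of higher level, and one would have to control the arithmetic quotient of $\HH$ to which the hull then maps.

\begin{problem}
Does $\log\irr(\Ag)$ have order $g^2\log g$?
\end{problem}

\noindent This is the order of the logarithm of the canonical volume, and we expect Theorem \ref{A} to be far from sharp. Our exponent comes from the factors $e^{O(\ell)}$ lost in Step 3 of Proposition \ref{hull} and in the construction of the sets $S_i$.

\begin{problem}
Does $\irr(\mathcal M_g)$ grow faster than every power of $g$?
\end{problem}

\noindent Our proof relies on the canonical class being a large multiple of $\lambda$. For $\mathcal M_g$ the coefficient of $\lambda$ is only $13$, so a different idea seems to be needed.

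\appendix
\section{Log Canonical Centers}

We collect here the facts about singularities of pairs used in \S2 and \S3. Let $P$ be a smooth variety and $\Delta$ an effective $\QQ$-divisor, and suppose that $(P,\Delta)$ is log canonical along a subvariety $C$. We count $P$ itself as a center.

Near the generic point of $C$, an intersection of log canonical centers is a union of centers. So there is a unique minimal center $Z\supseteq C$, and it is normal along $C$ \cite[\S1]{Ka1}.

Suppose that the base ideal $\mathfrak a$ of a linear series vanishes on $C$ but not on $Z$. Add to $\Delta$ the average of many general members, multiplied by the log canonical threshold of $\mathfrak a$ along $C$. The new pair is log canonical along $C$, and its minimal center lies in the intersection of $Z$ with the zero locus of $\mathfrak a$. This is what we call cutting down $Z$. We also use the semicontinuity of thresholds in families \cite[\S9.5.D]{PAG}.

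If $P$ is projective and $A$ is any ample $\QQ$-divisor, then Kawamata's subadjunction theorem (\cite{Ka2}, \cite[\S\S8.6--8.7]{Ko}) states that on the normalization of $Z$,
\begin{equation}\label{subadj}
(K_P+\Delta+A)|_{Z^\nu}-K_{Z^\nu}\quad\text{is $\QQ$-effective.}
\end{equation}

\begin{lemma}\label{cut}
Let $z$ be a smooth point of the center $Z$, and let $B\subseteq Z$ be a smooth germ of codimension $d$ through $z$. If an ideal $\mathfrak a$ satisfies $\mathfrak a\cdot\OO_Z\subseteq\mathcal I_B^m$, then $(P,\Delta+c\,\mathfrak a)$ is not log canonical at $z$ for $c>d/m$.
\end{lemma}

\begin{proof}
We may take $\mathfrak a$ to be the full preimage of $\mathcal I_B^m$. Translating $B$ inside $Z$ and using semicontinuity, we may also assume that $z$ is general. The case $Z=P$ is clear. Otherwise take a log resolution with a divisor of log discrepancy $0$ that dominates $Z$, and a general point of this divisor over $z$. Consider the monomial valuation with weight $m$ on the divisor and weight $1$ on the $d$ equations of $B$. It has log discrepancy $d$, and value $\ge m$ on $\mathfrak a$.
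\end{proof}

\begin{lemma}\label{nonvan}
Let $Y$ be a normal projective variety of dimension $d$, let $L$ be ample and globally generated, and let $M$ be a Weil divisor. If $M-K_Y-(d+1)L$ is big, then $|M|\neq\varnothing$.
\end{lemma}

\begin{proof}
On a resolution $Y'$, choose a big integral divisor $M'$ that pushes forward to $M-K_Y-(d+1)L$. This is possible by adding exceptional divisors. Members of $|L|$ through a general point give a $\QQ$-divisor of class $dL$ whose multiplier ideal has an isolated zero there. By Nadel vanishing, $K_{Y'}+M'+(d+1)L$ has a section that does not vanish at this point. Push it forward to $Y$.
\end{proof}

\end{document}
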